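\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathsf E}
\newcommand{\A}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\overline m}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Euler equations and weak shocks for a disordered anharmonic chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a chain of anharmonic oscillators with random masses, evolving by Newton's equations without noise. At low temperature $T$, stretch, momentum and energy follow the nonlinear Euler equations in the hyperbolic scaling, as long as the flow is smooth, with an error $o(T)$. This error is smaller than the thermal energy, so adiabatic heating and thermal pressure are captured. The number of particles may be sent to infinity before $T\to0$. For small waves sent into a chain at rest we go beyond the breaking time. They obey a Burgers equation whose viscosity is proportional to the variance of the masses, and long pulses converge to its inviscid entropy solution. No ergodic property of the dynamics is assumed.
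\end{abstract}

\maketitle

\section{Introduction}

Take particles of masses $m_x$ joined by identical springs with potential $V$:
$$
\mathcal H=\sum_x\Big(\frac{p_x^2}{2m_x}+V(q_{x+1}-q_x)\Big).
$$
Write $r_x=q_{x+1}-q_x$, $v_x=p_x/m_x$ and $e_x=\frac12m_xv_x^2+V(r_x)$. Newton's equations are
\begin{equation}\label{newton}
\dot r_x=v_{x+1}-v_x,\qquad m_x\dot v_x=V'(r_x)-V'(r_{x-1}).
\end{equation}
When space and time are rescaled by the same large factor $N$, the densities $\rho$, $\om u$, $e$ of stretch, momentum and energy are expected to solve the Euler equations
\begin{equation}\label{euler}
\partial_t\rho=\partial_yu,\qquad \om\,\partial_tu=\partial_y\tau,\qquad \partial_te=\partial_y(u\tau).
\end{equation}
Here $\om$ is the mean mass and $\tau$ is the thermodynamic tension. Once shocks appear, one expects them to dissipate mechanical energy.

For nonlinear forces, the derivations of \eqref{euler} at positive temperature add a noise that makes the dynamics ergodic \cite{OVY,EO}. Results in the presence of shocks use a strong noise as an artificial viscosity \cite{Fr,MO}. Without noise, smooth solutions have been derived at zero temperature, where the energy equation carries no information \cite{EM,OT}. Recent accounts of deterministic anharmonic chains are \cite{BCM,GLM}.

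Bernardin, Huveneers and Olla \cite{BHO} found that random masses can do the work of the noise when $V$ is quadratic; see \cite{Ha,HH} for extensions. Anderson localization keeps the heat in place while sound goes through. In that case the sound waves are linear, the temperature never changes, and no shock forms. The proof follows the eigenmodes over the whole macroscopic time. This is impossible in an anharmonic chain, where localization is expected to be destroyed \cite{DS}.

We show that disorder can replace noise in the anharmonic chain too, in two regimes.

\subsection{Smooth flows}
Theorem \ref{thm:euler} concerns flows of arbitrary amplitude at a small temperature $T$. Around a stretch $\rho$, thermal fluctuations see a harmonic chain of stiffness $V''(\rho)$. Two facts then close the equations. First, compression multiplies all frequencies by the same factor, so the tension depends on the total thermal energy and not on how the modes share it. Second, a disordered harmonic chain carries no stationary energy current. As a result the temperature at each point stays proportional to $\sqrt{V''(\rho)}$, and it acts back on the flow through the tension.

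The difficulty is that we let $N\to\infty$ at fixed $T$, so the flow lasts far longer than any harmonic approximation. We use that approximation only on time intervals of fixed length, and join the intervals with Yau's relative entropy method \cite{Y}. The errors are bounded by the relative entropy, with a constant that does not depend on the length of the intervals. We therefore never have to decide whether the chain thermalizes. Localization was used to bound equilibrium currents of weakly anharmonic chains in \cite{BH,Hu}.

\subsection{Shocks}
With equal masses, small long waves follow the Korteweg--de Vries equation \cite{SW}, for which wave breaking produces oscillations and not shocks \cite{LL}. With random masses, a wave loses energy by backscattering. For linear waves this is the O'Doherty--Anstey theory \cite{CF,FGPS}. For water waves over a random bottom, an asymptotic analysis of Fouque, Garnier and Nachbin \cite{FGN} leads to a viscous Burgers equation. For anharmonic chains, McGinnis and Wright \cite{MW} justified the Korteweg--de Vries equation under a condition on the masses that excludes independent ones.

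Theorem \ref{thm:burgers} derives the viscous Burgers equation from \eqref{newton}, for independent masses of any fixed variance. The scattered waves take a fraction of order one of the energy, and the main task is to show that they do not refocus. For long pulses we obtain shocks that satisfy the entropy condition, from a reversible dynamics.

\subsection{What remains open}
We do not prove that \eqref{euler} is exact at a fixed temperature: our error, relative to the thermal energy, vanishes only as $T\to0$. Shocks are obtained only at small amplitude, in a chain initially at rest.

\section{Model and results}

\subsection{Hamiltonian model}
The masses are i.i.d.\ with values in a compact subset of $(0,\infty)$, mean $\om$ and variance $\sigma^2>0$. No density is required, so binary mixtures are included. We put $\mu_x=m_x-\om$. The potential $V$ is smooth and
$$
0<\inf V''\le\sup V''<\infty .
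$$
We set $c=\sqrt{V''}$ and $\gamma=c'/c=V'''/(2V'')$. The expectation over initial data at fixed masses is $\langle\cdot\rangle$, and $\E$ is the expectation over both.

\subsection{Euler equations and local Gibbs states}
In equilibrium at temperature $\theta$, tension $\tau$ and velocity $u$, the sites are independent, with weight $\exp(-[\frac12m_x(v_x-u)^2+V(r_x)-\tau r_x]/\theta)$. By Laplace's method, the mean stretch and the mean energy satisfy
\begin{equation}\label{state}
\tau=V'(\rho)+\gamma(\rho)\theta,\qquad e=\tfrac12\om u^2+V(\rho)+\theta
\end{equation}
up to $O(\theta^2)$. We close \eqref{euler} with \eqref{state}. For smooth solutions, the energy equation is equivalent to
\begin{equation}\label{adiabatic}
\partial_t\big(\theta/c(\rho)\big)=0 .
\end{equation}

Fix smooth functions $\rho_0,u_0$ and $\vartheta_0>0$ on $\R/\Z$, and let $(\rho,u,\theta)$ be the solution with initial data $(\rho_0,u_0,T\vartheta_0)$. Let $t_*$ be such that the solution for $T=0$ is smooth on $[0,t_*]$. By \eqref{adiabatic}, $(\rho,u)$ solves a smooth $O(T)$ perturbation of the strictly hyperbolic system for $T=0$. Hence for small $T$ the solution exists on a slightly longer interval, and $\rho$, $u$, $\log(\theta/T)$ and all their derivatives are bounded uniformly in $T$ \cite[Chapter 2]{Ma}.

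Consider \eqref{newton} on the ring $\Z/N\Z$. The local Gibbs state $\psi_t$ is the probability density on $\R^{2N}$ given by the product of the above weights, with $\theta,\tau,u$ evaluated at $(x/N,t)$. We start from $\psi_0$, call $\pi_t$ the density at time $Nt$, and set $H(t)=\int\pi_t\log(\pi_t/\psi_t)$.

\subsection{Evolution of the conserved fields}

\begin{Theorem}\label{thm:euler}
Let $g\in C^\infty(\R/\Z)$. As $T\to0$ and $NT\to\infty$, uniformly in $t\in[0,t_*]$, we have $\E H(t)=o(N)$ and
$$
\E\Big|\frac1N\sum_xg\Big(\frac xN\Big)\,(r_x,p_x,e_x)(Nt)-\int_0^1g(y)\,(\rho,\om u,e)(y,t)\,\dd y\Big|\le o(T)+\frac C{\sqrt N}.
$$
\end{Theorem}

\begin{Remark}
There is no upper bound on $N$. In particular, the left-hand side divided by $T$ vanishes if $N\to\infty$ first and $T\to0$ afterwards. The disorder cannot be dropped: for equal masses and quadratic $V$ the statement is false \cite[Section 1.1]{BHO}.
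\end{Remark}

\subsection{Weak shocks}
Now take particles $x\ge1$, initially with $r_x=v_x=0$ and $r_0=0$. They are driven by a piston with prescribed velocity
$$
v_0(t)=\eps U_0(\eps t),\qquad U_0\in C_c^\infty((0,\infty)).
$$
We choose the normalization $\om=1$ and $V'(r)=r+\alpha r^2+O(r^3)$. The wave reaches the site $x$ at about the time $t_x=\sum_{y=1}^x(1+m_y)/2$. Its rescaled profile is
$$
U^\eps(X,\eta)=\eps^{-1}v_x(t_x+\eta/\eps),\qquad x=\lfloor X/\eps^2\rfloor ,
$$
with $v_x(t)=0$ for $t\le0$.

\begin{Theorem}\label{thm:burgers}
As $\eps\to0$, $U^\eps$ converges in probability in $L^2_{\rm loc}([0,\infty)\times\R)$ to the solution of
\begin{equation}\label{burgers}
\partial_XU+\alpha U\partial_\eta U=\nu\,\partial_\eta^2U,\qquad U(0,\cdot)=U_0,\qquad \nu=\sigma^2/8 .
\end{equation}
\end{Theorem}

\begin{Corollary}\label{cor:entropy}
Let the piston velocity be $\eps U_0(t/N)$ with $N=\Lambda/\eps$. As $\eps\to0$ and then $\Lambda\to\infty$, the field $\eps^{-1}v_x(t_x+N\eta)$, $x=\lfloor NX/\eps\rfloor$, converges in probability in $L^2_{\rm loc}$ to the entropy solution of $\partial_XU+\alpha U\partial_\eta U=0$ with datum $U_0$.
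\end{Corollary}

Indeed, Theorem \ref{thm:burgers} for the datum $U_0(\cdot/\Lambda)$ gives, after rescaling, equation \eqref{burgers} with viscosity $\nu/\Lambda$. The limit of vanishing viscosity is the entropy solution \cite{Ho}.

\begin{Remark}
The proof shows that $\sum_xr_x^2=O(\eps)$, so only the values of $V$ near $0$ matter. Theorem \ref{thm:burgers} and Corollary \ref{cor:entropy} therefore cover the polynomial Fermi--Pasta--Ulam--Tsingou potentials.
\end{Remark}

Sections \ref{sec:entropy}--\ref{sec:fields} prove Theorem \ref{thm:euler}, and Section \ref{sec:shocks} proves Theorem \ref{thm:burgers}. Each proof uses one lemma on the harmonic chain. Both lemmas are proved in Section \ref{sec:harmonic}.

\section{Evolution of the relative entropy}\label{sec:entropy}

\subsection{Fluctuation variables}
We write $s=Nt$ for the microscopic time and a dot for $\dd/\dd s$. In a term with index $x$, macroscopic functions are evaluated at $(x/N,t)$, and $c,\gamma$ stand for $c(\rho),\gamma(\rho)$. Define
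\begin{gather*}
\delta_x=r_x-\rho,\qquad w_x=v_x-u,\qquad f_x=V'(r_x)-V'(\rho),\qquad n_x=f_x-c^2\delta_x,\\
E_x=\tfrac12m_xw_x^2+V(r_x)-V(\rho)-V'(\rho)\delta_x,\\
z_x=(a_x,b_x)=\theta^{-1/2}(c\,\delta_x,\sqrt{m_x}\,w_x),\qquad \Gamma_x=|z_x|^2\min(1,\sqrt T|z_x|).
\end{gather*}
By Taylor's formula and the bounds on $V''$, the ratio $E_x/\theta$ is comparable to $|z_x|^2$, and
\begin{equation}\label{taylor}
\Big|\frac{E_x}\theta-\frac{|z_x|^2}2\Big|+\Big|\frac{n_x}\theta-\gamma a_x^2\Big|\le C\Gamma_x,\qquad |n_x|\le C\sqrt T|z_x|\min(1,\sqrt T|z_x|).
\end{equation}
We put $h(t)=\E H(t)/N$ and $\mathcal E(t)=N^{-1}\E\sum_xE_x/\theta$. Let $G$ be the standard Gaussian law of $z\in\R^{2N}$.

\begin{Lemma}\label{lem:entropy}
For every function $F$ of $z$ and of the masses, at time $Nt$,
$$
\langle F\rangle\le CH(t)+\log\int e^F\dd G+C\sqrt TN .
$$
\end{Lemma}

\begin{proof}
Under $\psi_t$ the $b_x$ are standard Gaussian, and $a_x$ has a density proportional to $e^{-\mathcal U_x(a)}$. Here $\mathcal U_x(a)\ge\kappa a^2-C$ for some $\kappa>0$, and $|\mathcal U_x(a)-a^2/2|\le C\sqrt T(1+|a|^3)$. So for $p=1+\kappa$ we have $\int(\dd\psi_t/\dd G)^p\dd G\le e^{C\sqrt TN}$. Let $p'$ be the conjugate exponent. The entropy inequality gives $\langle F\rangle/p'\le H(t)+\log\int e^{F/p'}\psi_t$, and H\"older's inequality concludes.
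\end{proof}

Taking $F=\frac14\sum_x\Gamma_x$, we get
\begin{equation}\label{gamma}
N^{-1}\E\sum_x\Gamma_x\le Ch(t)+C\sqrt T .
\end{equation}

We have $-\log\psi_t=\sum_x(E_x/\theta-\gamma\delta_x+\log Z_x)$, with $Z_x=2\pi\theta c^{-1}m_x^{-1/2}(1+O(\sqrt T))$. By \eqref{adiabatic}, $\log Z_x$ is constant in time up to $O(\sqrt T)$. By Liouville's theorem, $\int\pi_t\log\pi_t$ is constant. Hence
\begin{equation}\label{hE}
h(t)=\mathcal E(t)-\mathcal E(0)+O\big(\sqrt T(1+\mathcal E(t))\big).
\end{equation}

\subsection{Averaging over the masses}
Subtracting \eqref{euler} from \eqref{newton} gives
\begin{equation}\label{dev}
\begin{split}
\dot\delta_x&=w_{x+1}-w_x+O(N^{-2}),\\
m_x\dot w_x&=f_x-f_{x-1}-N^{-1}\big(\mu_x\partial_tu+\partial_y(\gamma\theta)\big)+O(N^{-2}).
\end{split}
\end{equation}

\begin{Lemma}\label{lem:mass}
If $g(y,t)$ and $\partial_tg$ are deterministic and bounded, then
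$$
\E\Big|\int_0^t\frac1N\sum_x\mu_x\,g\,w_x\,\dd t'\Big|\le\frac C{\sqrt N}\Big(\sqrt T\sup_{t'\le t}\mathcal E(t')^{1/2}+\frac1N\Big).
$$
\end{Lemma}

\begin{proof}
Write $\mu_xg=\bar g+\chi_x-\chi_{x-1}$, where $\bar g=N^{-1}\sum_x\mu_xg$ and $\chi_0=0$. Then $\E\bar g^2\le C/N$ and $\E(\chi_x^2+(\partial_t\chi_x)^2)\le CN$. The term with $\bar g$ is bounded by Cauchy--Schwarz. By \eqref{dev}, the remaining sum is
$$
-\frac1N\sum_x\chi_x\big(N^{-1}\partial_t\delta_x+O(N^{-2})\big).
$$
Integrate by parts in time and use Cauchy--Schwarz again.
\end{proof}

\subsection{Energy balance}
By \eqref{dev},
\begin{equation}\label{balance}
\dot E_x=w_{x+1}f_x-w_xf_{x-1}+\frac{n_x\partial_t\rho-\mu_xw_x\partial_tu}N+O\Big(\Big(\frac TN+\frac1{N^2}\Big)\sqrt T|z_x|\Big).
\end{equation}
Introduce the quadratic forms
$$
j_x=a_xb_{x+1}/\sqrt{m_{x+1}},\qquad k_x=a_x^2-b_x^2 .
$$
The first is the harmonic energy current, up to a factor. The second measures the defect of equipartition. Divide \eqref{balance} by $\theta$ and sum by parts. Using \eqref{taylor} and $\partial_t\theta=\gamma\theta\,\partial_t\rho$, we find
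\begin{equation}\label{production}
\frac{\dd}{\dd t}\sum_x\frac{E_x}\theta=\sum_x\Big(c\,\frac{\partial_y\theta}\theta\,j_x+\frac{\gamma\,\partial_t\rho}2\,k_x-\frac{\partial_tu}\theta\mu_xw_x+\mathcal R_x\Big),
\end{equation}
where
$$
\sum_x|\mathcal R_x|\le C\sum_x\Big(\Gamma_x+\frac{|z_x|^2}N+\Big(\sqrt T+\frac1{N\sqrt T}\Big)|z_x|\Big).
$$
By Lemma \ref{lem:mass}, the term with $\mu_x$ contributes at most $C(NT)^{-1/2}(1+\sup\mathcal E^{1/2})$ to $\mathcal E(t)$. The other terms are at most $C\sum_x(1+|z_x|^2)$. Since $\mathcal E$ is finite by conservation of energy, Gronwall's lemma gives
\begin{equation}\label{apriori}
\sup_t\mathcal E(t)\le C
\end{equation}
on an interval slightly longer than $[0,t_*]$. The next section proves the following estimate.

\begin{Proposition}\label{prop:closure}
Let $q_x=j_x$ or $q_x=k_x$. Let $\beta(y,t)$ be deterministic and bounded in $C^1$, uniformly in $T$. Then, uniformly in $t\le t_*$,
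$$
\int_0^t\frac1N\E\sum_x\beta\,q_x\,\dd t'\le C\int_0^th(t')\,\dd t'+o(1).
$$
\end{Proposition}

Together with \eqref{gamma}, \eqref{hE} and \eqref{production}, it gives $h(t)\le C\int_0^th+o(1)$. Thus $\sup_{t\le t_*}h(t)\to0$, which is the first claim of Theorem \ref{thm:euler}.

\section{Averaging of the thermal currents}

The harmonic chain with unit stiffness is $\dot z=\A z$, where $\A$ is the skew-symmetric matrix
$$
(\A z)_x=\Big(\frac{b_{x+1}}{\sqrt{m_{x+1}}}-\frac{b_x}{\sqrt{m_x}},\ \frac{a_x-a_{x-1}}{\sqrt{m_x}}\Big).
$$
For a matrix $Q$, let $Q^\ell=\ell^{-1}\int_0^\ell e^{-\xi\A}Qe^{\xi\A}\dd\xi$. Let $J$ be the symmetric matrix of the form $\sum_xq_x$.

\begin{Lemma}\label{lem:current}
For $q=j$ and for $q=k$, we have $\lim_{\ell\to\infty}\lim_{N\to\infty}N^{-1}\E\|J^\ell\|_\HS^2=0$.
\end{Lemma}

To prove Proposition \ref{prop:closure}, fix $\ell\ge1$ and $K\ge4$. In this section $C$ does not depend on $\ell$ or $K$, while $o(1)$ refers to the limit with $\ell$ and $K$ fixed.

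\subsection{Local comparison with the harmonic flow}
Let $\varphi_y=e^{-|y|/\ell}$, where $|y|$ is the distance to $0$ on the ring, and put
$$
Y_x(z)=1+\frac1\ell\sum_y\varphi_{y-x}|z_y|^2,\qquad \|z\|_x^2=\sum_y\varphi_{y-x}^2|z_y|^2 .
$$
Fix $x$ and $s$, and let $c_x(s)$ be the value of $c$ at $(x/N,s/N)$. For $0\le\xi\le\ell$ we compare
$$
Z(\xi)=z\big(s+\xi/c_x(s)\big)\qquad\text{and}\qquad\zeta(\xi)=e^{\xi\A}z(s).
$$

We have $|\varphi_{y+1}-\varphi_y|\le C\varphi_y/\ell$. As soon as $N\sqrt T\ge\ell$, \eqref{balance} shows that the derivative of $\sum_y\varphi_{y-x}E_y/\theta$ is at most $C\ell^{-1}\sum_y\varphi_{y-x}(1+|z_y|^2)$. The same computation applies to the harmonic flow. By Gronwall's lemma,
\begin{equation}\label{local}
Y_x(Z(\xi))+Y_x(\zeta(\xi))\le CY_x(z(s)).
\end{equation}

Next, \eqref{dev} and \eqref{taylor} give
$$
|(Z'-\A Z)_y|\le C\sum_{|y'-y|\le1}\Big(\sqrt T|Z_{y'}|^2+\frac{\ell+|y-x|}N|Z_{y'}|\Big)+\frac C{N\sqrt T}.
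$$
Note that $\sum_y\varphi_{y-x}^2|Z_y|^4\le(\ell Y_x(Z))^2$. So if $Y_x(z(s))\le K$, then \eqref{local} gives $\|Z'-\A Z\|_x=o(1)$. The group $e^{\xi\A}$ grows at rate at most $C/\ell$ in the norm $\|\cdot\|_x$. Hence $\|Z-\zeta\|_x=o(1)$ in this case. If $Y_x(z(s))>K$, we use only \eqref{local}.

Let $\bar q_x=\sum_y\varphi_{y-x}^2q_y/\sum_y\varphi_y^2$. We have shown that
\begin{equation}\label{compare}
|\bar q_x(Z(\xi))-\bar q_x(\zeta(\xi))|\le o(1)+CY_x\mathbf 1\{Y_x>K\},\qquad Y_x=Y_x(z(s)),
\end{equation}
where $o(1)$ is deterministic and uniform in $x,s,\xi$.

\subsection{Regions of high energy}
The weights $\varphi_y/\ell$ have total mass at most $3$. By Jensen's inequality,
$$
\sum_xY_x\mathbf 1\{Y_x>K\}\le8\sum_y\big(|z_y|^2-K/8\big)_+ .
$$
Under $G$, the mean of $\exp\frac14(|z_y|^2-K/8)_+$ is $1+e^{-K/16}$. Lemma \ref{lem:entropy} therefore gives
\begin{equation}\label{hot}
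\frac1N\E\sum_xY_x\mathbf 1\{Y_x>K\}\le C\big(h+e^{-K/16}+\sqrt T\big).
\end{equation}

\subsection{Proof of Proposition \ref{prop:closure}}
We must bound $N^{-2}\int_0^{Nt}\E\sum_x\beta\,q_x(z(s))\,\dd s$. By \eqref{apriori}, replacing $q_x$ by $\bar q_x$ costs $O(\ell/N)$. Replacing $\bar q_x(z(s))$ by $\ell^{-1}\int_0^\ell\bar q_x(Z(\xi))\dd\xi$ also costs $O(\ell/N)$, since the deterministic change of variable $s\mapsto s+\xi/c_x(s)$ has Jacobian $1+O(\ell/N)$. We then replace $Z$ by $\zeta$, using \eqref{compare} and \eqref{hot}.

This leaves the quadratic form $z(s)\cdot Q^\ell z(s)$, where $Q$ is the symmetric matrix of $\sum_x\beta\,\bar q_x$. We have $\|Q^\ell\|\le\|Q\|\le C$ and $\Tr Q^\ell=\Tr Q=0$. For a symmetric traceless matrix $M$ with $\|M\|\le\frac14$,
$$
\log\int e^{z\cdot Mz}\dd G=-\tfrac12\Tr\log(1-2M)\le2\|M\|_\HS^2 .
$$
So Lemma \ref{lem:entropy} gives $\langle z\cdot Q^\ell z\rangle\le C(H+\|Q^\ell\|_\HS^2+\sqrt TN)$.

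View $\beta$ as a multiplication operator. Then $\|Q-\beta J\|\le C\ell/N$ and $\|[\beta,e^{\xi\A}]\|\le C\xi/N$. Hence $\|Q^\ell\|_\HS\le C\|J^\ell\|_\HS+C\ell/\sqrt N$. Altogether,
$$
\int_0^t\frac1N\E\sum_x\beta q_x\,\dd t'\le C\int_0^th+C\Big(\frac1N\E\|J^\ell\|_\HS^2+e^{-K/16}\Big)+o(1).
$$
Since $C$ does not depend on $\ell$ or $K$, Lemma \ref{lem:current} concludes the proof. \qed

\section{Evolution of stretch, momentum and energy}\label{sec:fields}

\subsection{Thermal energy and thermal tension}
Let $g$ be bounded, and apply Lemma \ref{lem:entropy} to $F=\kappa|\sum_xg\,(a_x^2-1)|$ with $\kappa$ small. This gives
$$
\E\Big|\frac1N\sum_xg\,(a_x^2-1)\Big|\le\frac C\kappa\Big(h+\sqrt T+\frac1N\Big)+C\kappa .
$$
So the left-hand side tends to $0$, and the same holds for $b_x$. With \eqref{taylor} and \eqref{gamma} we obtain
\begin{equation}\label{thermal}
\E\Big|\frac1N\sum_xg\,(E_x-\theta)\Big|+\E\Big|\frac1N\sum_xg\,(n_x-\gamma\theta)\Big|=o(T),
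\end{equation}
uniformly in time and in $g$ with a given bound.

\subsection{End of the proof of Theorem \ref{thm:euler}}
The entropy bound alone controls $\delta$ and $w$ only up to $o(\sqrt T)$. We improve this by duality. Let $(g_1,g_2)$ solve
$$
\partial_tg_1=c^2\partial_yg_2,\qquad\om\,\partial_tg_2=\partial_yg_1,
$$
with prescribed smooth values at time $t$. The derivatives of $g_1,g_2$ are bounded uniformly in $T$. Put $I=N^{-1}\sum_x(g_1\delta_x+g_2m_xw_x)$. By \eqref{dev} and a summation by parts,
$$
\frac{\dd I}{\dd t}=\frac1N\sum_x\Big(\mu_xw_x\partial_tg_2-(n_x-\gamma\theta)\partial_yg_2-\mu_xg_2\partial_tu+O\Big(\frac{1+|z_x|}N\Big)\Big).
$$
The first term is controlled by Lemma \ref{lem:mass} and the second by \eqref{thermal}. The third is $O(N^{-1/2})$ in $L^2$.

At time $0$ we have $\langle w_x\rangle=0$ and $\langle V'(r_x)\rangle=\tau$. The latter reads $c^2\langle\delta_x\rangle=\gamma\theta-\langle n_x\rangle$, which is $O(T^{3/2})$ by \eqref{taylor}. The sites are independent, so $\E|I(0)|\le C(T^{3/2}+N^{-1/2})$. Therefore
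$$
\E|I(t)|\le o(T)+CN^{-1/2}.
$$
The theorem follows from this bound, from \eqref{thermal}, and from the identities
$$
r_x=\rho+\delta_x,\qquad p_x=m_xu+m_xw_x,\qquad e_x=\tfrac12m_xu^2+V(\rho)+E_x+u\,m_xw_x+V'(\rho)\delta_x .
$$
In these identities, replacing $m_xu$ and $m_xu^2$ by $\om u$ and $\om u^2$ costs $O(N^{-1/2})$ after summation against $g$. \qed

\section{Propagation of weak shocks}\label{sec:shocks}

\subsection{A linear comparison solution}
Let $U$ solve \eqref{burgers}, and put
$$
v^B_x(t)=\eps U\big(\eps^2x,\eps(t-t_x)\big).
$$
By the Hopf--Cole formula, $U$ and its derivatives decay faster than any exponential in $\eta$, locally uniformly in $X$. Note also that $\frac12\le t_{x+1}-t_x\le C$.

We consider times $t\le A\eps^{-2}$, for a fixed $A$. Let $n=\lfloor X_*\eps^{-2}\rfloor$, where $X_*$ is large compared with $A$. Let $\tilde m_x=m_x$ for $x\le n$ and $\tilde m_x=1$ for $x>n$. Let $S_x=\alpha(v^B_x)^2\mathbf 1\{x<n\}$. We define $(\tilde F,\tilde v)$ as the solution for $t\in\R$, vanishing at $t=-\infty$, of
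\begin{equation}\label{linear}
\partial_t\tilde F_x=\tilde v_{x+1}-\tilde v_x+\partial_tS_x\ \ (x\ge0),\qquad\tilde m_x\partial_t\tilde v_x=\tilde F_x-\tilde F_{x-1}\ \ (x\ge1),
\end{equation}
with $\tilde v_0=v_0$. This solution contains all the scattered waves.

The source $\partial_t^{k+1}S$ has $\ell^2$ norm $O(\eps^{k+5/2})$, and it acts during a time $O(\eps^{-2})$. The boundary condition can be removed by subtracting $\chi(\eps x)v_0(t)$, with $\chi$ a cutoff. This creates a source whose $k$-th time derivative has norm $O(\eps^{k+3/2})$, and which acts during a time $O(\eps^{-1})$. The homogeneous flow conserves energy. Therefore, for all masses and all times,
\begin{equation}\label{bounds}
\|\partial_t^k(\tilde F,\tilde v)\|_2\le C_k\eps^{k+1/2},\qquad\|\partial_t^k(\tilde F,\tilde v)\|_\infty\le C_k\eps^{k+1}.
\end{equation}
The second bound follows from the first, because $\|g\|_\infty^2\le2\|g\|_2\|g_{\cdot+1}-g\|_2$ and \eqref{linear} expresses differences as time derivatives. For $t\le0$ only the tail of $S$ contributes, and both bounds gain a factor $\eps e^{\eps t}$.

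The energy with weight $e^{\eps x}$ grows at most like $e^{C\eps t}$, with a rate $C$ independent of $X_*$. So for $X_*$ large, the $\ell^2$ norm of $\partial_t^k(\tilde F,\tilde v)$ over $x\ge n$ is $O(e^{-1/\eps})$ for all $t\le A\eps^{-2}$.

\subsection{The scattered waves do not refocus}
For $0\le x<n$, let $D_x$ be either of the two differences $\tilde v_x-v_x^B$ and $\tilde F_x+v^B_x$. Put
$$
d_x(\Omega)=\int_\R e^{(i\eps\Omega-\eps^2)t}D_x(t)\,\dd t .
$$

\begin{Lemma}\label{lem:pulse}
\textup{(a)} For each $K$, $\E|d_x(\Omega)|^4$ is bounded uniformly in $|\Omega|\le K$, $x<n$ and small $\eps$.

\textup{(b)} Let $x=\lfloor X/\eps^2\rfloor$ with $0<X<X_*$. If $\Omega_1,\dots,\Omega_4$ are nonzero and have distinct absolute values, then $\E\prod_id_x(\Omega_i)\to0$.
\end{Lemma}

The difference $D$ is not small in energy norm. We claim that it is small in the supremum norm:
\begin{equation}\label{sup}
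\E\,\eps^2\int_0^{A/\eps^2}\big(\eps^{-1}\|D\|_\infty+\eps^{-2}\|\partial_tD\|_\infty\big)\dd t\to0 .
\end{equation}

Convolve $e^{-\eps^2t}D$ in time with $\eps K\kappa(\eps Kt)$, where $\kappa$ is real, $\int\kappa=1$ and $\hat\kappa\in C_c^\infty$. By \eqref{bounds}, this changes the function by $O(\eps/K)$ and its time derivative by $O(\eps^2/K)$. So we may fix $K$. The convolution, and its time derivative divided by $\eps$, are real functions of the form
$$
P_x(t)=\frac\eps{2\pi}\int\chi(\Omega)d_x(\Omega)e^{-i\eps\Omega t}\dd\Omega,\qquad\chi\in C_c^\infty .
$$
By \eqref{linear} and \eqref{bounds}, $|P_x|\le C\eps$ and $|P_{x+1}-P_x|\le C\eps^2$. Hence $(\|P\|_\infty/\eps)^5\le C\eps^{-3}\sum_{x<n}P_x^4$. On the other hand,
$$
\eps^{-3}\int P_x^4\,\dd t=\frac1{(2\pi)^3}\int\prod_{i=1}^4\chi(\Omega_i)d_x(\Omega_i)\,\dd\Omega_1\dd\Omega_2\dd\Omega_3,\qquad\Omega_4=-\Omega_1-\Omega_2-\Omega_3 .
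$$
Lemma \ref{lem:pulse} and dominated convergence give $\eps^2\sum_{x<n}\E\,\eps^{-3}\int P_x^4\dd t\to0$. This proves \eqref{sup}.

\subsection{Proof of Theorem \ref{thm:burgers}}
Let $\tilde r_x=(V')^{-1}(\tilde F_x)=\tilde F_x-\alpha\tilde F_x^2+O(\tilde F_x^3)$. The pair $(\tilde r,\tilde v)$ solves \eqref{newton} up to two residuals,
$$
\mathcal R^1_x=\partial_t(\tilde r_x-\tilde F_x+S_x),\qquad\mathcal R^2_x=(m_x-\tilde m_x)\partial_t\tilde v_x .
$$
Both are exponentially small on $x\ge n$, and $\mathcal R^2$ vanishes on $x<n$. For $x<n$ and $D=\tilde F+v^B$,
$$
\mathcal R^1=2\alpha\big(v^B\partial_tD-D\,\partial_t\tilde F\big)+O(\tilde F^2|\partial_t\tilde F|).
$$
So by \eqref{bounds},
$$
\|\mathcal R^1\|_2+\|\mathcal R^2\|_2\le C\eps^{5/2}\big(\eps^{-1}\|D\|_\infty+\eps^{-2}\|\partial_tD\|_\infty+\eps\big).
$$

Following \cite{Da}, consider the relative energy
$$
\mathcal D=\sum_x\Big(\tfrac12m_x(v_x-\tilde v_x)^2+V(r_x)-V(\tilde r_x)-V'(\tilde r_x)(r_x-\tilde r_x)\Big).
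$$
We differentiate as in \eqref{balance}. There is no boundary term, since $v_0=\tilde v_0$. We get
$$
\dot{\mathcal D}\le C\|\partial_t\tilde r\|_\infty\mathcal D+C\big(\|\mathcal R^1\|_2+\|\mathcal R^2\|_2\big)\sqrt{\mathcal D}.
$$
Here $\|\partial_t\tilde r\|_\infty\le C\eps^2$ and $\mathcal D(0)\le C\eps^3$. By Gronwall's lemma and \eqref{sup}, $\sup_{t\le A/\eps^2}\mathcal D(t)/\eps$ is bounded and tends to $0$ in probability.

Finally, fix $X_0$ and $\eta_0$, and take $A$ large. The integral of $|U^\eps-U|^2$ over $[0,X_0]\times[-\eta_0,\eta_0]$ is at most
$$
C\eps\int_0^{A/\eps^2}\sum_{x<n:\,|t-t_x|\le\eta_0/\eps}|v_x-v_x^B|^2\,\dd t+o(1).
$$
The sum has $O(1/\eps)$ terms, so it is at most $C\mathcal D+C\eps^{-1}\|D\|_\infty^2$, now with $D=\tilde v-v^B$. By \eqref{bounds} and \eqref{sup}, the integral tends to $0$ in probability. \qed

\section{The harmonic chain: stationary currents and pulses}\label{sec:harmonic}

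\subsection{Proof of Lemma \ref{lem:current}}
The link between transfer matrices and heat currents is classical \cite{CL,MI}. The following version needs no regularity of the mass distribution.

Consider $\A$ and $J$ on $\ell^2(\Z;\R^2)$, with basis vectors $e_x^a,e_x^b$. For a random matrix $M$ that is covariant under shifts, let $\tr M=\E(\langle e^a_0,Me^a_0\rangle+\langle e_0^b,Me_0^b\rangle)$. This trace is cyclic. Expanding $e^{\xi\A}$ in powers, we see that $N^{-1}\E\|J^\ell\|_\HS^2\to\tr(J^\ell J^\ell)$ as $N\to\infty$. Note that $\A$ has no kernel in $\ell^2$.

For $q=k$, the matrix $J$ anticommutes with $\A$. Then $J^\ell=\ell^{-1}\int_0^\ell e^{-2\xi\A}\dd\xi\,J$ tends strongly to $0$, and dominated convergence concludes.

Let $q=j$. We apply von Neumann's ergodic theorem in the Hilbert space with norm $(\tr M^*M)^{1/2}$. It shows that $J^\ell$ converges to a limit $J^\infty$ with $\tr(J^\infty J^\infty)=\tr(J^\infty J)$. Along a subsequence the convergence is almost surely strong. Hence $J^\infty$ is symmetric, is bounded by a constant $C_0$, and commutes with $\A$. Put $\mathcal B=J^\infty+C_0\ge0$. Since $\tr J=0$, it suffices to show that $\tr(\mathcal BJ)=0$.

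Write $\A=\int i\omega\,\Pi(\dd\omega)$. The matrix elements of $\mathcal B\,\Pi(\dd\omega)$ have a density $M(\omega)$ with respect to a scalar measure. For almost every $\omega$, the matrix $M(\omega)$ is positive semidefinite and its columns solve $\A z=i\omega z$. The space of solutions has dimension two, so $M(\omega)$ is a sum of two terms $zz^*$, with $z$ a solution.

For a solution, set $y_x=ib_x/\sqrt{m_x}$ and $\mathbf y_x=(a_x,y_{x+1})$. Then
$$
\mathbf y_x=\mathsf T_x\mathbf y_{x-1},\qquad\mathsf T_x=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix}\begin{pmatrix}1&\omega m_x\\0&1\end{pmatrix}\in SL_2(\R).
$$
The current $\mathsf j=\operatorname{Re}(a_x\bar b_{x+1})/\sqrt{m_{x+1}}$ is, up to a fixed sign, the determinant of the real matrix $(\operatorname{Re}\mathbf y_x,\operatorname{Im}\mathbf y_x)$. So it does not depend on $x$. Inverting this matrix at $x=0$, we also get
\begin{equation}\label{wronskian}
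\|\mathsf T_x\cdots\mathsf T_1\|\,|\mathsf j|\le|\mathbf y_0|\,|\mathbf y_x| .
\end{equation}

It follows that the signed measure
$$
\mathcal J(\dd\omega)=\operatorname{Re}\langle e_x^a,\mathcal B\,\Pi(\dd\omega)e^b_{x+1}\rangle/\sqrt{m_{x+1}}
$$
does not depend on $x$. It is then invariant under shifts of the masses, so it is \emph{deterministic}. Its total mass is $\tr(\mathcal BJ)$. Integrating \eqref{wronskian} and taking expectations,
$$
\int\E\|\mathsf T_x\cdots\mathsf T_1\|\;|\mathcal J|(\dd\omega)\le C\|\mathcal B\|\le C\qquad\text{for all }x .
$$

Furstenberg's theorem \cite{Fu} states that products of bounded i.i.d.\ matrices in $SL_2(\R)$ grow exponentially, almost surely, if the group generated by their support is not compact and preserves no finite set of lines. For $\omega\ne0$, two distinct masses give a nontrivial upper triangular unipotent element. Its only finite orbit of lines is the first axis, which $\mathsf T_x$ does not preserve. So the theorem applies, and Fatou's lemma gives $|\mathcal J|(\R\setminus\{0\})=0$. Since $\Pi(\{0\})=0$, we conclude that $\mathcal J=0$. \qed

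\subsection{Proof of Lemma \ref{lem:pulse}}
We adapt the diffusion approximation of \cite{CF,FGPS} to a lattice with a distributed source.

\emph{Transfer matrices.} Let $\omega=\eps\Omega+i\eps^2$. Denote by $v_x,F_x,\hat S_x$ the integrals of $\tilde v_x,\tilde F_x,S_x$ against $e^{i\omega t}\dd t$. Equation \eqref{linear} becomes
$$
v_{x+1}=v_x-i\omega F_x+i\omega\hat S_x,\qquad F_{x+1}=F_x-i\omega\tilde m_{x+1}v_{x+1}.
$$
Define $k=\omega+O(\eps^3)$ by $2\sin(k/2)=\omega$. Define the amplitudes $\Psi_x=(R_x,L_x)$ by
$$
(v_x,F_x)=e^{i\eps\Omega x}R_x\,(1,-e^{ik/2})+e^{-i\eps\Omega x}L_x\,(1,e^{-ik/2}).
$$
For $1\le x\le n$, a direct computation gives
\begin{equation}\label{recursion}
\Psi_x=\bigg[1+\frac{i\omega\mu_x}{2\cos(k/2)}\begin{pmatrix}1&e^{-2i\eps\Omega x}\\-e^{2i\eps\Omega x}&-1\end{pmatrix}\bigg]\begin{pmatrix}e^{i(k-\eps\Omega)}&0\\0&e^{-i(k-\eps\Omega)}\end{pmatrix}(\Psi_{x-1}+\mathsf s_{x-1}).
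\end{equation}
With the notation $\hat g(\Omega)=\int e^{i\Omega\eta}g(\eta)\dd\eta$ and $\Theta_x=e^{i\omega t_x-i\eps\Omega x}$, the source is
$$
\mathsf s_x=\eps^2\,\frac{i\alpha\Omega}2\,\Theta_x\,\widehat{U^2}(\eps^2x,\Omega)\,(1,e^{2i\eps\Omega x})+O(\eps^3).
$$
At the piston, $R_0+L_0=\hat U_0(\Omega)+O(\eps)$. At the other end $L_n=0$, since the solution is in $\ell^2$. Moreover
\begin{equation}\label{dx}
d_x(\Omega)=\pm e^{i\eps\Omega x}\big(R_x-\Theta_x\hat U(\eps^2x,\Omega)\big)+e^{-i\eps\Omega x}L_x+O\big(\eps(1+|\Psi_x|)\big).
\end{equation}

\emph{Moments.} Let $\Phi_x$ be the fundamental matrix of \eqref{recursion}, which has determinant $1$. Each step consists of a centered increment $O(\eps)$ and a drift $O(\eps^2)$. By the inequalities of Burkholder and Gronwall, $M=\max_{x\le n}\|\Phi_x\|$ has moments of all orders, bounded uniformly in $\eps$.

Variation of constants gives $\Psi_x=\Phi_x(\Psi_0+\sum_{y<x}\Phi_y^{-1}\mathsf s_y)$. The two boundary conditions form a linear system for $\Psi_0$, with determinant $\Delta=(\Phi_n)_{22}-(\Phi_n)_{21}$. This determinant is the value $v_0$ of the source-free $\ell^2$ solution with $\Psi_n=(1,0)$. For that solution, a summation by parts gives
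$$
-\operatorname{Re}(\bar F_0v_0)=\eps^2\sum_{x\ge0}\big(|F_x|^2+\tilde m_{x+1}|v_{x+1}|^2\big)\ge M^{-4}/C .
$$
As $|F_0|\le CM$, we get $|\Delta|\ge M^{-5}/C$. Hence $|\Psi_x|\le CM^C$, and all moments of $d_x$ are bounded. This proves (a).

\emph{Diffusion limit.} By the functional central limit theorem, the processes
$$
\eps\sum_{x\le X/\eps^2}\mu_x\qquad\text{and}\qquad\eps\sum_{x\le X/\eps^2}\mu_xe^{2i\eps\Omega_jx}\quad(j=1,\dots,4)
$$
converge jointly to independent Brownian motions $W$ and $B_j$. The first is real, with $(\dd W)^2=\sigma^2\dd X$. The others are complex, with $|\dd B_j|^2=\sigma^2\dd X$ and $(\dd B_j)^2=0$. This is where we use that the $|\Omega_j|$ are distinct and nonzero.

We now use \cite[Theorem 5.4]{KP}. Suppose that the drivers of a linear equation are sums of martingales with bounded variance and processes of bounded variation, and that they converge in law. Then the solutions converge jointly with them to the solution of the limiting It\^o equation. Thus the four fundamental matrices converge in law, uniformly on $[0,X_*]$, together with $\Theta_x\to\Theta(X)=e^{i\Omega W(X)/2-X}$.

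We pass to the limit in the variation of constants formula, using the lower bound on $\Delta$. The oscillating component of $\mathsf s_x$ disappears by the Riemann--Lebesgue lemma. For each frequency, $\Psi_x$ converges to the solution, defined by the same formula, of
\begin{equation}\label{sde}
\begin{split}
\dd R&=-R\,\dd X+\tfrac{i\Omega}2(R\,\dd W+L\,\dd\bar B)+\tfrac{i\alpha\Omega}2\Theta\,\widehat{U^2}\,\dd X,\\
\dd L&=L\,\dd X-\tfrac{i\Omega}2(R\,\dd B+L\,\dd W),
\end{split}
\end{equation}
with $R(0)+L(0)=\hat U_0$ and $L(X_*)=0$. Given $W$, the four limits are independent. By \eqref{dx} and the moment bounds, (b) follows once we show
\begin{equation}\label{mean}
\E[R(X)\,|\,W]=\Theta(X)\hat U(X,\Omega),\qquad\E[L(X)\,|\,W]=0 .
\end{equation}

\emph{Conditional mean.} By linearity, it is enough to study the response to a unit jump of $R$ at a point $X'\ne X$. The datum $\hat U_0$ is such a jump at $X'=0$. For source-free solutions, It\^o's formula gives
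\begin{equation}\label{flux}
\dd(|R|^2-|L|^2)=-2(|R|^2+|L|^2)\,\dd X .
\end{equation}
This is an identity for the fundamental matrix, so it holds for anticipating boundary data as well.

Let $[X_-,X_+]$ be the interval with endpoints $X$ and $X'$. The medium outside it acts only through two boundary conditions: $R=\lambda_-L$ just to the left of $X_-$, and $L=\lambda_+R$ just to the right of $X_+$. By \eqref{flux}, $|\lambda_\pm|\le1$. Given $W$, the coefficients $\lambda_-$, $\lambda_+$ and the increments of $B$ in the interval are independent. Again by \eqref{flux}, the solution in the interval is holomorphic in $(\lambda_-,\lambda_+)$ on the closed bidisc, and it is bounded there by a polynomial in the supremum of the fundamental matrix.

The substitution $B\to e^{i\phi}B$, $L\to e^{i\phi}L$ preserves the equations and the law of $B$. Applied on $[X_+,X_*]$, it shows that the conditional law of $\lambda_+$ is rotation invariant. By the mean value property we may set $\lambda_+=0$. Next apply it on $[X_-,X_+]$, with $\lambda_-$ held as a parameter; it sends $\lambda_-$ to $e^{-i\phi}\lambda_-$. The conditional mean of $R(X)$ is then a rotation invariant holomorphic function of $\lambda_-$, so it is constant. The conditional mean of $L(X)$ is holomorphic and homogeneous of degree $-1$ under rotations, so it vanishes. We may therefore set $\lambda_-=0$ too.

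If $X<X'$, this gives $R(X)=0$. If $X>X'$, it gives $R(X)=1/\Phi_{22}$, where $\Phi$ is now the fundamental matrix from $X'$ to $X$. By \eqref{flux}, $|\Phi_{12}|<|\Phi_{22}|$. It\^o's formula yields
$$
\frac1{\Phi_{22}}=\frac{\Theta(X)}{\Theta(X')}\,e^{-\sigma^2\Omega^2(X-X')/8}\exp\Big(\frac{i\Omega}2\int_{X'}^X\frac{\Phi_{12}}{\Phi_{22}}\,\dd B\Big).
$$
Since $(\dd B)^2=0$, the last factor has conditional mean $1$. Summing over the sources,
$$
\E[R(X)\,|\,W]=\Theta(X)\Big(e^{-\nu\Omega^2X}\hat U_0+\frac{i\alpha\Omega}2\int_0^Xe^{-\nu\Omega^2(X-X')}\,\widehat{U^2}(X')\,\dd X'\Big).
$$
By Duhamel's formula for \eqref{burgers}, the bracket equals $\hat U(X,\Omega)$. This proves \eqref{mean}. \qed

\end{document}
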